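\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\op{\mathrm{op}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jn}{Join}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator*{\hocolim}{hocolim}

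\title[Configuration spaces of products with a sphere]{Homotopy invariance of configuration spaces of products with a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the configuration spaces of a closed smooth manifold $M$ become homotopy invariants after $M$ is multiplied by a sphere $S^r$ with $r\equiv 3 \pmod 4$ and $r\geq 7\dim M+3$. One sphere works for every number of points. The equivalences are integral and respect the symmetric groups, and the fundamental group is arbitrary. The result follows from a form of the real Adams conjecture for configuration spaces: in a stable range, the configuration spaces of the sphere bundle of a vector bundle depend only on its fiber homotopy type.
\end{abstract}

\maketitle

\section{Introduction}

For a space $X$, let $F_k(X)$ be the space of ordered $k$-tuples of distinct points of $X$, with its free action of the symmetric group $\Sigma_k$. A homotopy equivalence of closed manifolds is rarely injective, so it induces no evident map of these spaces. It is an old problem to decide how much of $F_k(M)$ is nevertheless determined by the homotopy type of a closed manifold $M$.

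The loop space of $F_k(M)$ is determined (\cite{Levitt}), and so is a sufficiently high suspension (\cite{AK}). For simply-connected smooth manifolds, the real homotopy type is determined (\cite{CW}, \cite{Idrissi}). The homotopy type itself is determined for two points in a $2$-connected manifold (\cite{Levitt}), and the recent preprint \cite{HighlyConnected} treats highly connected manifolds, with the number of points limited by the connectivity. However, homotopy invariance is false in general. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, but their configuration spaces are not (\cite{LS}).

One may hope to restore invariance by multiplying $M$ by a fixed space. Products with $\RR$ were studied in \cite{Jourdan}. Raptis and Salvatore proved that $F_2(M\times X)$ is a homotopy invariant of the closed smooth manifold $M$ when $X$ is contractible and is not a point, and they asked whether this also holds for $X=S^1$ (\cite{RS}). We consider the following form of the problem, which allows any sphere but asks for all numbers of points.

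\begin{question}\label{question}
Given $m$, is there a sphere $S^r$ such that, for every $k$, the homotopy type of $F_k(M\times S^r)$ is a homotopy invariant of the closed smooth $m$-manifold $M$?
\end{question}

The question cannot be answered by showing that the products are homeomorphic. Homotopy equivalent manifolds can have different rational Pontryagin classes, and these classes distinguish the products for every $r$ (see Example \ref{example}). Moreover, $r$ has to be chosen before $k$, while the dimensions of the cells of the configuration spaces grow with $k$.

We answer Question \ref{question} affirmatively (for the full statement, see Theorem \ref{main}).

\begin{theorem}\label{intro}
Let $M$ and $N$ be homotopy equivalent closed connected smooth manifolds of dimension $m\geq 1$. Let $r\geq 7m+3$ and $r\equiv 3\pmod 4$. Then $F_k(M\times S^r)$ and $F_k(N\times S^r)$ are $\Sigma_k$-equivariantly homotopy equivalent for every $k$.
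\end{theorem}

In particular, the unordered configuration spaces are homotopy equivalent. The congruence on $r$ is not needed if $M$ and $N$ are simple homotopy equivalent, or if $S^r$ is replaced by $\RR^r$.

Surgery theory identifies $M\times S^r$ with the sphere bundle of a fiber homotopy trivial vector bundle over $N$. We show that configuration spaces cannot tell such a bundle from the trivial one (Theorem \ref{bundles}). The method comes from the proofs of the Adams conjecture. We use Galois automorphisms of \'etale homotopy types as in \cite{Quillen68} and \cite{Sullivan}, and the reduction to $2$-plane bundles as in \cite{Quillen71}, \cite{BG} and \cite{Becker}. Galois actions on the little disks operads of higher dimension were constructed in \cite{BH} from the action in dimension $2$, using the product theorem of \cite{BW} (see also \cite{DHK}). Our formula for joins (Proposition \ref{join}) plays a similar role.

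The main difficulty is the prime $2$. There complex vector bundles do not suffice, and the configuration spaces of a real $2$-plane bundle have no evident algebraic structure, since a reflection of the plane is not holomorphic. We get around this by adding the determinant line. The group $O(2)$ acts algebraically on the resulting sphere $S^2=\CC P^1$, and we build spheres of higher dimension as joins of copies of $\CC P^1$.

We do not claim that the bound on $r$ is optimal. Our method says nothing about spheres of small dimension, and in particular it does not settle the case $X=S^1$ raised in \cite{RS}.

\section{Graph configuration spaces and the configuration class}\label{graphs}

Fix an integer $k\geq 1$ for the rest of the paper. None of our bounds will depend on $k$. Let $\cG$ be the category of graphs $\Gamma=(V,E)$ with at most $k$ vertices and without loops or multiple edges. A morphism is any map of vertex sets which takes edges to edges. Let $\cP$ be the $\infty$-category of presheaves of spaces on $\cG$.

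\begin{definition}
The \textbf{graph configuration presheaf} $U_X\in\cP$ of a Hausdorff space $X$ is
\[
U_X(\Gamma)=\{x\in X^V : x_v\neq x_w \text{ for all } vw\in E\}.
\]
\end{definition}

These spaces appear in \cite{EH}. The value on the complete graph with $k$ vertices is $F_k(X)$.

We repeatedly use the following \emph{covering theorem} (\cite[Theorem A.3.1]{HA}). Let $i\mapsto W_i$ be an order preserving map from a poset to the open subsets of a space $W$. Suppose that, for each $w\in W$, the subposet $\{i: w\in W_i\}$ is weakly contractible. Then $\hocolim_i W_i\to W$ is a weak equivalence. The hypothesis holds if each of these subposets has a least or a greatest element, or is cofiltered.

We first express the presheaf of a join in terms of the presheaves of its factors. Let $B$ be an open subset of the simplex $\Delta^{s-1}$, with barycentric coordinates $t=(t^1,\dots,t^s)$. For nonempty finite complexes $X_1,\dots,X_s$, let $B[X_1,\dots,X_s]$ be the part of the join $X_1*\dots*X_s$ lying over $B$. A point of it consists of $t\in B$ and a point $x^i\in X_i$ for each $i$ with $t^i>0$. We need two cases. For $B=\Delta^{s-1}$ we get the whole join. For $s=2$, $X_2$ a point and $B=\{t^2>0\}$, we get the open cone on $X_1$.

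Let $\Gamma=(V,E)$. Consider the poset of tuples $\delta=(E_0,E_1,\dots,E_s)$ of subsets of $E$ whose union is $E$. Let $Z_\delta\subset B^V$ be the open set defined by the following conditions:
\begin{itemize}
\item $t_v\neq t_w$ for each $vw\in E_0$;
\item $t^i_v>0$ and $t^i_w>0$ for each $vw\in E_i$ with $i\geq 1$.
\end{itemize}
For fixed $\delta$, consider the poset of tuples $S=(S_1,\dots,S_s)$ of subsets of $V$ such that $S_i$ contains the endpoints of all edges in $E_i$. Put
\[
Z_\delta(S)=\{t\in Z_\delta : t^i_v=0 \text{ whenever } v\notin S_i\}.
\]

\begin{definition}
For a presheaf of spaces $A$ on $\cG^s$, define
\begin{equation}\label{join-formula}
\Jn_B(A)(\Gamma)=\hocolim_{\delta}\int^{S} Z_\delta(S)\times A\big((S_1,E_1),\dots,(S_s,E_s)\big).
\end{equation}
The maps in the homotopy colimit go from larger $\delta$ to smaller $\delta$. A morphism $\Gamma'\to\Gamma$ acts by taking the preimages of the sets $E_i$ and $S_i$ and by pulling back the coordinates $t_v$. This makes $\Jn_B(A)$ a presheaf on $\cG$.
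\end{definition}

The spaces $Z_\delta(S)$ are the intersections of $Z_\delta$ with faces of the polytope $(\Delta^{s-1})^V$. Hence they are subcomplexes of a triangulation of $Z_\delta$, and $Z_\delta(S)\cap Z_\delta(S')=Z_\delta(S\cap S')$. So $Z_\delta(-)$ is a projectively cofibrant diagram, and the coend in \eqref{join-formula} is a homotopy coend.

Thus \eqref{join-formula} only involves homotopy colimits of the values of $A$. It follows that $\Jn_B$ preserves objectwise weak equivalences and objectwise $\FF_p$-homology equivalences. It also follows that $\Jn_B$ is defined for presheaves with values in any cocomplete $\infty$-category, and that it commutes with colimit preserving functors between such categories.

\begin{proposition}\label{join}
There is a weak equivalence of presheaves
\[
\Jn_B(U_{X_1}\times\dots\times U_{X_s})\longrightarrow U_{B[X_1,\dots,X_s]},
\]
where the product is the external product. It is equivariant for continuous group actions on the $X_i$. For $B=\Delta^{s-1}$, it is also compatible with permutations of the factors.
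\end{proposition}

\begin{proof}
For this presheaf, the coend in \eqref{join-formula} is the open subset $W_\delta$ of $B[X_1,\dots,X_s]^V$ on which $t\in Z_\delta$ and $x^i_v\neq x^i_w$ for all $vw\in E_i$, $i\geq 1$. Since every edge belongs to some $E_i$, the set $W_\delta$ lies in $U_{B[X_1,\dots,X_s]}(\Gamma)$.

Take a point of the latter space. Let $E_0$ be the set of edges with $t_v\neq t_w$. For $i\geq 1$, let $E_i$ be the set of edges for which $x^i_v$ and $x^i_w$ are both defined and are different. These sets cover $E$, and they form the greatest $\delta$ such that $W_\delta$ contains the point. Now apply the covering theorem. The map is induced by the inclusions of the $W_\delta$, so it is natural in $\Gamma$ and has the stated symmetries.
\end{proof}

For a prime $p$, let $L_p$ denote Bousfield localization of spaces with respect to $\FF_p$-homology, applied objectwise to presheaves. On simply-connected spaces it is $p$-completion. For $P\in\cP$, we regard $B\Aut(P)$ as the component of $P$ in the space $\cP^{\simeq}$ of objects of $\cP$. We write $S(\xi)$, $D(\xi)$ and $E(\xi)$ for the sphere bundle, the disk bundle and the total space of a real vector bundle $\xi$.

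\begin{definition}
Let $\xi$ be a real vector bundle of rank $n$ over $K$. Its \textbf{configuration class} is the composition
\[
c(\xi):K\longrightarrow BO(n)\longrightarrow B\Aut(U_{S^{n-1}})\subset\cP^{\simeq},
\]
which classifies the family of presheaves $x\mapsto U_{S(\xi_x)}$. Its \textbf{$p$-adic configuration class} is $c_p(\xi)=L_p\circ c(\xi)$.
\end{definition}

The sphere of a direct sum is the join of the spheres, and a Euclidean space is the open cone on its sphere. So Proposition \ref{join} and the K\"unneth theorem give the following.

\begin{corollary}\label{sum}
The homotopy class of $c(\xi\oplus\eta)$ depends only on those of $c(\xi)$ and $c(\eta)$. The same holds for $c_p$. The homotopy class of the family $x\mapsto U_{\xi_x}$ depends only on that of $c(\xi)$.
\end{corollary}

The configuration class only records configurations in a single fiber. We next show that it determines the configuration spaces of the total space.

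\begin{proposition}\label{total}
Let $\xi$ and $\eta$ be vector bundles of the same rank over a smooth manifold $N$ without boundary. Suppose that $c(\xi)$ and $c(\eta)$ are homotopic. Then there are $\Sigma_k$-equivariant homotopy equivalences
\[
F_k(S(\xi))\simeq F_k(S(\eta)),\qquad F_k(E(\xi))\simeq F_k(E(\eta)).
\]
\end{proposition}

\begin{proof}
Choose a Riemannian metric on $N$. Consider the tuples $O=(O_1,\dots,O_k)$ of strongly convex open geodesic balls, any two of which are equal or disjoint. Order them by inclusion. Let $\Gamma_O$ be the graph on $\{1,\dots,k\}$ in which distinct $i,j$ are adjacent when $O_i=O_j$. Note that $O\leq O'$ implies $\Gamma_O\subset\Gamma_{O'}$.

Let $\Phi$ be a presheaf on $\cG$ with values in fibrations over $N$. For a subgraph $\Gamma\subset\Gamma_O$ containing all $k$ vertices, put
\begin{align*}
Z(O,\Gamma)&=\{x\in O_1\times\dots\times O_k : \text{if $i\neq j$ and $x_i=x_j$, then $ij$ is an edge of $\Gamma$}\},\\
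\Phi(O,\Gamma)&=\prod_{C}\Phi(C)|_{O_C}.
\end{align*}
Here $C$ runs over the components of $\Gamma$, and $O_C$ is the common ball of the vertices of $C$. Both spaces are covariant in $O$. The first is covariant in $\Gamma$ and the second is contravariant in $\Gamma$. Define
\[
T_O(\Phi)=\hocolim_{\Gamma\subset\Gamma'\subset\Gamma_O} Z(O,\Gamma)\times\Phi(O,\Gamma'),\qquad T(\Phi)=\hocolim_O T_O(\Phi).
\]
In the first homotopy colimit, the maps enlarge $\Gamma$ and shrink $\Gamma'$. The group $\Sigma_k$ acts on $T(\Phi)$ by relabelling. An objectwise weak equivalence $\Phi\to\Phi'$ over $N$ induces an equivariant map $T(\Phi)\to T(\Phi')$ which is a weak equivalence.

Let $Y$ be $S(\xi)$ or $E(\xi)$, and let $X$ be its fiber. Let $\Phi_Y(\Gamma)$ be the bundle over $N$ whose fiber at $b$ is $U_{Y_b}(\Gamma)$. Choose an orthogonal connection on $\xi$. A point of $Z(O,\Gamma)\times\Phi_Y(O,\Gamma')$ consists of $x=(x_i)$, a point $b_C\in O_C$ for each component $C$ of $\Gamma'$, and points $y_i\in Y_{b_C}$ for $i\in C$. Transport $y_i$ along the minimal geodesic from $b_C$ to $x_i$. If $i\neq j$ and $x_i=x_j$, then $ij$ is an edge of $\Gamma'$, so $y_i$ and $y_j$ are distinct and are transported along the same path. Hence the resulting $k$ points of $Y$ are distinct. This construction is compatible with all the structure maps, so it gives an equivariant map
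\[
T(\Phi_Y)\longrightarrow F_k(Y).
\]

We claim that this map is a weak equivalence. Let $F_O\subset F_k(Y)$ be the part over $O_1\times\dots\times O_k$. The tuples $O$ whose product contains a given point of $N^k$ form a cofiltered poset. So $F_k(Y)\simeq\hocolim_O F_O$, and it suffices to treat $T_O(\Phi_Y)\to F_O$ for one $O$.

Trivialize $\xi$ over the balls of $O$. Deforming the connection to the product connection changes this map by a homotopy. For the product connection, the map forgets the contractible factors $O_C$ and is then induced by the inclusions of the open sets $Z(O,\Gamma)\times U_X(\Gamma')$ in $F_O$. Among the pairs $\Gamma\subset\Gamma'$ whose open set contains a given point $(x,y)$, there is a least one. Its graph $\Gamma$ has the edges $ij$ with $x_i=x_j$, and its graph $\Gamma'$ has the edges $ij$ of $\Gamma_O$ with $y_i\neq y_j$. The covering theorem proves the claim.

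Let $Y'$ be the corresponding bundle of $\eta$. By the hypothesis and Corollary \ref{sum}, the presheaves $\Phi_Y$ and $\Phi_{Y'}$ are connected by a zig-zag of objectwise weak equivalences of fibrations over $N$. So $F_k(Y)$ and $F_k(Y')$ are connected by a zig-zag of equivariant maps which are weak equivalences. Both are manifolds with free $\Sigma_k$-actions, so they are equivariantly homotopy equivalent.
\end{proof}

To pass from the $p$-adic classes to the integral class, we need the following lemma. It is proved in Section \ref{finite}. We write $\Aut_1$ for the identity component of $\Aut$, so that $B\Aut_1$ is the universal cover of $B\Aut$.

\begin{lemma}\label{hasse}
Let $n\geq 4$ and $P=U_{S^{n-1}}$. The homotopy groups of $B\Aut_1(P)$ are finitely generated. For every prime $p$, the map $B\Aut_1(P)\to B\Aut_1(L_pP)$ is a $p$-completion.
\end{lemma}

\section{Main Theorems}

Throughout this section $m\geq 1$. We begin with the result for vector bundles.

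\begin{theorem}\label{bundles}
Let $K$ be a finite connected complex of dimension at most $m$. Let $\xi$ and $\eta$ be real vector bundles of rank $n$ over $K$.
\begin{enumerate}
\item If $n\geq 7m+3$ and $S(\xi)$ is stably fiber homotopy trivial, then $c(\xi)$ is null-homotopic.
\item If $n\geq 8m+3$ and $S(\xi)$, $S(\eta)$ are stably fiber homotopy equivalent, then $c(\xi)$ and $c(\eta)$ are homotopic.
\end{enumerate}
\end{theorem}

The converses hold as well, by evaluation on the graph with one vertex. We deduce the theorem from its $p$-adic version.

\begin{lemma}\label{padic}
Under the assumptions of Theorem \ref{bundles}(1), the class $c_p(\xi)$ is null-homotopic for every prime $p$.
\end{lemma}

This lemma is proved in Section \ref{padic-proof}.

\begin{proof}[Proof of Theorem \ref{bundles}]
(1) Let $P=U_{S^{n-1}}$. The bundle $\xi$ is orientable, so $c(\xi)$ lifts to a map $\widetilde c:K\to B\Aut_1(P)$. A lift of a null-homotopic map to a covering space is null-homotopic. So Lemma \ref{padic} shows that $\widetilde c$ becomes null-homotopic in $B\Aut_1(L_pP)$ for each $p$. By Lemma \ref{hasse}, the product of these spaces is the profinite completion of $B\Aut_1(P)$.

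Sullivan's Hasse principle (\cite[Theorem 3.2]{Sullivan}) states that two maps from a finite complex to a nilpotent space of finite type are homotopic if they become homotopic in its profinite completion. Hence $\widetilde c$ is null-homotopic.

(2) Write $\xi\cong\xi_0\oplus\RR^{n-m}$ with $\xi_0$ of rank $m$. Let $\zeta$ be a bundle of rank $n-m$ in the stable class of $\eta-\xi$. Then $\eta\cong\xi_0\oplus\zeta$, since these bundles are stably isomorphic and $n>m$. Part (1) applies to $\zeta$. By Corollary \ref{sum}, $c(\eta)\simeq c(\xi_0\oplus\RR^{n-m})=c(\xi)$.
\end{proof}

We now relate homotopy equivalences of manifolds to vector bundles. Parts (1) and (2) of the next lemma are classical and go back to Mazur (\cite{Mazur}). Part (3) is an application of the Rothenberg sequence.

\begin{lemma}\label{surgery}
Let $f:N\to M$ be a homotopy equivalence of closed connected smooth $m$-manifolds, and let $n\geq m+5$. There is a vector bundle $\xi$ of rank $n$ over $N$ such that $S(\xi)$ is stably fiber homotopy trivial and the following hold.
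\begin{enumerate}
\item $M\times\RR^n$ is diffeomorphic to $E(\xi)$.
\item If $f$ is simple, then $M\times S^{n-1}$ is diffeomorphic to $S(\xi)$.
\item If $n$ is divisible by $4$, then $M\times S^{n-1}$ is homeomorphic to $S(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $(f,0)$ by an embedding of $N$ in the interior of $M\times D^n$, and let $\xi$ be its normal bundle. Its stable class is $f^*TM-TN$. It is stably fiber homotopy trivial, because the stable fiber homotopy type of the tangent bundle of a closed manifold is a homotopy invariant (\cite{Atiyah}).

Let $H$ be the complement of the interior of $D(\xi)$ in $M\times D^n$. Since $n\geq 3$, this is an $h$-cobordism from $Y=S(\xi)$ to $M\times S^{n-1}$, and its torsion is that of $f$. Part (2) follows from the $s$-cobordism theorem. Part (1) follows because an $h$-cobordism of dimension at least $6$ becomes a product when one end is deleted.

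For (3), let $\pi=\pi_1N$, with the orientation character $w$ of $N$. Since $\xi$ is orientable, $Y$ has the same fundamental group and orientation character. Let $g:M\to N$ be a homotopy inverse of $f$, and let $\tau\in\Wh(\pi)$ be its torsion. A retraction of $H$ onto $Y$ gives a homotopy equivalence of triads
\[
G:(H;Y,M\times S^{n-1})\longrightarrow(Y\times I;Y\times 0,Y\times 1),
\]
which is the identity on $Y$ and has torsion $\tau$. The duality formula for $g$ gives $\tau+(-1)^m\overline\tau=0$. The same formula for $G$ shows that its restriction $G_1$ to $M\times S^{n-1}$ has torsion $\tau+(-1)^{m+n}\overline\tau=0$.

So $G$ is a degree one normal map which is a simple homotopy equivalence on the boundary. It has a surgery obstruction $\alpha\in L^s_{m+n}(\pi,w)$. In the simple topological structure set of $Y$, the class of $G_1$ is the result of the action of $\alpha$ on the identity.

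The obstruction of such a homotopy equivalence is the image of the class of its torsion under the Rothenberg homomorphism (\cite[Section 4]{Shaneson})
\[
\widehat H^{m+n+1}(\ZZ/2;\Wh(\pi))\longrightarrow L^s_{m+n}(\pi,w).
\]
Now consider $g\times\mathrm{id}:M\times\CC P^{n/2}\to N\times\CC P^{n/2}$. It is a homotopy equivalence of closed $(m+n)$-manifolds with torsion $(n/2+1)\tau$. The number $n/2+1$ is odd and the Tate group has exponent $2$. Hence the surgery obstruction of $g\times\mathrm{id}$ is also $\alpha$.

Therefore $\alpha$ is in the image of the assembly map on $H_{m+n}(N\times\CC P^{n/2};\mathbb L_\bullet)$. Here $\mathbb L_\bullet$ is the $1$-connective quadratic $L$-spectrum, and homology is twisted by $w$ (\cite[Section 18 and Appendix A]{Ranicki}). Since $n>m$, the bundle $Y\to N$ has a section. Naturality along $N\times\CC P^{n/2}\to N\to Y$ shows that $\alpha$ is in the image of $H_{m+n}(Y;\mathbb L_\bullet)$. By the topological surgery exact sequence, $\alpha$ acts trivially. Thus $G_1$ is homotopic to a homeomorphism.
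\end{proof}

\begin{theorem}\label{main}
Let $M$ and $N$ be homotopy equivalent closed connected smooth $m$-manifolds, and let $r\geq 7m+3$. For every $k$, the following hold $\Sigma_k$-equivariantly.
\begin{enumerate}
\item If $r\equiv 3\pmod 4$, then $F_k(M\times S^r)\simeq F_k(N\times S^r)$.
\item If $M$ and $N$ are simple homotopy equivalent, then $F_k(M\times S^r)\simeq F_k(N\times S^r)$.
\item $F_k(M\times\RR^r)\simeq F_k(N\times\RR^r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma \ref{surgery} with $n=r+1$ in the first two cases and with $n=r$ in the third. It identifies the product of $M$ with $S(\xi)$ or $E(\xi)$, respectively. By Theorem \ref{bundles}(1), $c(\xi)$ is homotopic to the configuration class of the trivial bundle over $N$. Now apply Proposition \ref{total}.
\end{proof}

Part (1) is Theorem \ref{intro}.

\begin{example}\label{example}
For each integer $j$ there is a closed smooth manifold $M_j$, homotopy equivalent to $\CC P^3$, with $p_1(M_j)=(4+24j)x^2$, where $x$ generates $H^2$ (\cite{Wall}). By the topological invariance of rational Pontryagin classes, the manifolds $M_j\times S^{47}$ are pairwise non-homeomorphic. By Theorem \ref{main}, for every $k$ their configuration spaces of $k$ points have a single equivariant homotopy type.
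\end{example}

\section{Proof of Lemma \ref{padic}}\label{padic-proof}

Fix a prime $p$. Choose an odd positive integer $q$, prime to $p$, which topologically generates $\ZZ_p^\times/\{\pm1\}$. For $p=2$ take $q=3$, and for odd $p$ take an odd primitive root modulo $p^2$.

Write $O(2)=S^1\rtimes\ZZ/2$, and let $\gamma$ be its standard representation. Let $\theta:O(2)\to O(2)$ be the $q$-th power on $S^1$ and the identity on $\ZZ/2$. For a representation $\beta$ of $O(2)$, let $\Ind\beta$ be the representation $\beta^{\oplus s}$ of the wreath product $O(2)\wr\Sigma_s$. Put
\[
R=\Ind(\gamma\oplus\det\gamma),\qquad R_q=\Ind(\theta^*\gamma\oplus\det\gamma).
\]
We regard these as vector bundles of rank $3s$ over $X_s=B(O(2)\wr\Sigma_s)$.

Let $D=\mu_{p^\infty}\rtimes\ZZ/2\subset O(2)$ and $\Pi=D\wr\Sigma_s$, both with the discrete topology. The map $B\mu_{p^\infty}\to BS^1$ is an $\FF_p$-homology equivalence. By the Serre spectral sequence, so is $B\Pi\to X_s$. The endomorphism $\theta$ restricts to an automorphism of $D$, and hence gives an automorphism of $\Pi$.

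Algebraic geometry enters only through the following lemma.

\begin{lemma}\label{galois}
For $s\geq 2$, the classes $c_p(R)$ and $c_p(R_q)$ become homotopic on $B\Pi$.
\end{lemma}

\begin{proof}
Stereographic projection identifies $S(\gamma\oplus\det\gamma)$ with $\CC P^1$. A rotation $\zeta\in S^1$ acts by $z\mapsto\zeta z$, and the generator of $\ZZ/2$ acts by $z\mapsto 1/z$. So $D$ acts by algebraic automorphisms. Consider
\[
A(\Gamma_1,\dots,\Gamma_s)=U_{\CC P^1}(\Gamma_1)\times\dots\times U_{\CC P^1}(\Gamma_s).
\]
This is a diagram of complex varieties, indexed by the category $\mathcal W=(\cG^{\op}\times D)^s\rtimes\Sigma_s$, where $D$ is viewed as a category with one object. The varieties are defined over $\QQ$. So are the maps induced by graph morphisms, by permutations and by $z\mapsto 1/z$.

Choose a field automorphism $\sigma$ of $\CC$ with $\sigma(\zeta)=\zeta^q$ for all $\zeta\in\mu_{p^\infty}$. Applying $\sigma$ to coordinates gives an automorphism of the underlying scheme of each of these varieties. It commutes with all maps defined over $\QQ$, and it conjugates $z\mapsto\zeta z$ into $z\mapsto\zeta^qz$. Thus it is an isomorphism $A\cong\theta^*A$ of $\mathcal W$-diagrams of schemes.

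Let $\mathcal C$ be the $\infty$-category of pro-objects in $p$-finite spaces. It is cocomplete. The pro-$p$ completion functor $X\mapsto\widehat X$ from spaces to $\mathcal C$ is left adjoint to the limit functor, so it preserves colimits. If $X$ is simply-connected and of finite type, the limit of $\widehat X$ is $L_pX$ (\cite{Sullivan}, \cite[Section 3]{DAG}).

The pro-$p$ \'etale homotopy type is a functor from schemes to $\mathcal C$. On complex varieties it is naturally equivalent to the pro-$p$ completion of the space of complex points (\cite[Section 12]{AM}, \cite[Section 8]{Friedlander}). Hence $\widehat A\simeq\theta^*\widehat A$ as $\mathcal W$-diagrams in $\mathcal C$.

Apply $\Jn_B$ with $B=\Delta^{s-1}$. By its symmetry, this functor turns a $\mathcal W$-diagram into a presheaf on $\cG$ with an action of $\Pi$. It commutes with pro-$p$ completion. By Proposition \ref{join}, it takes $A$ to $U_{S(R)}$ and $\theta^*A$ to $U_{S(R_q)}$. So the pro-$p$ completions of $U_{S(R)}$ and $U_{S(R_q)}$ are equivalent as presheaves with $\Pi$-action.

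Each space $U_{S(R)}(\Gamma)$ is semialgebraic, and it is the complement of submanifolds of codimension $3s-1\geq 3$ in a product of simply-connected spheres. So it is simply-connected and of finite type. Passing to limits, we get an equivalence $L_pU_{S(R)}\simeq L_pU_{S(R_q)}$ of functors $B\Pi\to\cP$. This is the required homotopy.
\end{proof}

We need two facts about real $K$-theory. Let $\psi^a$ denote the Adams operations.

\begin{lemma}\label{character}
Let $C$ be a finite complex with a map to $X_s$. In $KO(C)\otimes\ZZ_p$ we have
\[
(\psi^q-1)(\Ind\gamma-2\Ind 1)=R_q-R.
\]
\end{lemma}

\begin{proof}
Let $S\subset\Sigma_s$ be a Sylow $p$-subgroup. By the transfer, pullback to a finite cover of degree prime to $p$ is injective on $KO\otimes\ZZ_p$. So it suffices to prove the identity for characters of $O(2)\wr S$.

The character of $\Ind\beta$ at $g=(g_1,\dots,g_s;u)$ is the sum of $\chi_\beta(g_i)$ over the fixed points $i$ of the permutation $u$. If $u\in S$, then $u^q$ and $u$ have the same fixed points, and the entry of $g^q$ at such a point is $g_i^q$. Since $q$ is odd, $\chi_\gamma(g_i^q)=\chi_\gamma(\theta g_i)$ for rotations and for reflections. Hence $\psi^q\Ind\gamma=\Ind\theta^*\gamma$ and $\psi^q\Ind 1=\Ind 1$ on $O(2)\wr S$.
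\end{proof}

The second fact is a standard consequence of the work of Adams.

\begin{lemma}\label{adams}
Let $K$ be a finite connected complex, and let $x\in\widetilde{KO}(K)$ be stably fiber homotopy trivial. Then $x=(\psi^q-1)y$ in $\widetilde{KO}(K)\otimes\ZZ_p$ for some $y$ in this group.
\end{lemma}

\begin{proof}
By \cite[Theorem 6.1]{AdamsII} and \cite[Theorem 1.1]{AdamsIII}, for every $e\geq 1$ the class $x$ is a sum of elements $a^e(\psi^a-1)y_a$ with $a\in\ZZ$ and $y_a\in\widetilde{KO}(K)$.

Put $\Lambda=\widetilde{KO}(K)\otimes\ZZ_p$ and $I=(\psi^q-1)\Lambda$. The terms with $p\mid a$ lie in $p^e\Lambda$. The operation $\psi^a$ on $\Lambda/p^e$ depends only on $a$ modulo a power of $p$ (\cite[Theorem 5.1]{AdamsII}), and $\psi^{-1}=1$. So for $p\nmid a$ it agrees with a power of $\psi^q$ on $\Lambda/p^e$. Hence $x\in I+p^e\Lambda$ for all $e$. Since $\Lambda$ is a finitely generated $\ZZ_p$-module, $x\in I$.
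\end{proof}

\begin{proof}[Proof of Lemma \ref{padic}]
Let $P=U_{S^{n-1}}$, and let $Z$ be the Postnikov section of $B\Aut_1(L_pP)$ with no homotopy above degree $m$. By Lemma \ref{hasse}, $Z$ is simply-connected and its homotopy groups are finitely generated $\ZZ_p$-modules. In particular, $Z$ is $p$-complete.

Since $n>m$, the spaces $BSO(n)$ and $BSO$ have the same $m$-th Postnikov section. So the map $BSO(n)\to B\Aut_1(L_pP)$ induces a map
\[
\overline c:BSO\longrightarrow Z,
\]
which factors through $L_pBSO$. For an oriented bundle $\eta$ of rank $n$ over a complex of dimension at most $m$, the class $c_p(\eta)$ is null-homotopic if and only if $\overline c\circ\eta$ is.

Since $q$ is odd, we may regard $\psi^q-1$ as a map $BO\to BSO$. It suffices to prove that
\begin{equation}\label{goal}
\overline c\circ(\psi^q-1):BO\longrightarrow Z
\end{equation}
is null-homotopic. Indeed, its extension to $L_pBO$ is then null-homotopic too. By Lemma \ref{adams}, the map $K\to L_pBSO$ given by $\xi$ factors through $\psi^q-1:L_pBO\to L_pBSO$. So $\overline c\circ\xi$ is null-homotopic.

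Let $s=2m+1$, and let $Q_s$ be the component of degree $s$ of $\Omega^\infty\Sigma^\infty(BO(2)_+)$. The virtual bundle $\gamma-2$ extends to an infinite loop map to $BO$. Let $\lambda:Q_s\to BO$ be its restriction. We use the following known facts.
\begin{enumerate}
\item[(a)] The map $\lambda$ has a homotopy section. This is Becker's theorem (\cite{Becker}, see also \cite{Kono}) that $\Omega^\infty\Sigma^\infty BO(2)\to BO$ is split, translated to the component $Q_s$.
\item[(b)] The canonical map $X_s\to Q_s$ is a homology isomorphism in degrees less than $s/2$. This combines the Barratt--Priddy--Quillen theorem with labels (\cite{Segal}) and homological stability (\cite{RW}).
\item[(c)] The restriction of $\lambda$ to $X_s$ is $\Ind\gamma-2\Ind 1$. This expresses that the infinite loop structure of $BO$ comes from the direct sum.
\end{enumerate}
By (a), it suffices to show that $h=\overline c\circ(\psi^q-1)\circ\lambda:Q_s\to Z$ is null-homotopic.

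We first restrict $h$ to $B\Pi$. Let $C$ be a finite $m$-skeleton of $X_s$, and let $C'$ be an $m$-skeleton of $B\Pi$. By cellular approximation, we may assume that $C'$ maps to $C$. We have
\[
n-3s\geq(7m+3)-(6m+3)=m.
\]
So there is a bundle $R^\perp$ of rank $n-3s$ over $C$ such that $R\oplus R^\perp$ is trivial. The bundle $R_q\oplus R^\perp$ is orientable of rank $n$, and its stable class is $R_q-R$. By (c) and Lemma \ref{character}, the restriction of $h$ to $C$ is $\overline c\circ(R_q\oplus R^\perp)$. Over $C'$, Lemma \ref{galois} and Corollary \ref{sum} give
\[
c_p(R_q\oplus R^\perp)\simeq c_p(R\oplus R^\perp),
\]
and the right hand side is null-homotopic. So $h$ is null-homotopic on $C'$. Since $\pi_iZ=0$ for $i>m$, it is null-homotopic on all of $B\Pi$.

The obstructions to extending this null-homotopy over $Q_s$ lie in $H^i(Q_s,B\Pi;\pi_iZ)$ for $i\leq m$. By (b), and since $B\Pi\to X_s$ is an $\FF_p$-homology equivalence, $H_i(Q_s,B\Pi;\FF_p)=0$ for $i\leq m$. Hence the relative cohomology vanishes in these degrees with coefficients in any finite abelian $p$-group. Passing to the limit, it vanishes with coefficients in any finitely generated $\ZZ_p$-module. Thus $h$ is null-homotopic, and so is \eqref{goal}.
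\end{proof}

\section{The automorphisms of $U_{S^{n-1}}$}\label{finite}

It remains to prove Lemma \ref{hasse}. Similar finiteness results for truncated operads are proved in \cite{KK}. In our setting some care is needed, because the automorphism group of a graph $\Gamma$ need not act freely on $U_X(\Gamma)$. This is why $\cG$ contains the non-injective graph morphisms.

Call an object of $\cP$ \textbf{finite} if it is obtained from representable presheaves by finitely many finite colimits.

\begin{proposition}\label{retract}
The presheaf $P=U_{S^{n-1}}$ is a retract of a finite presheaf.
\end{proposition}

\begin{proof}
For $\epsilon>0$, let $P^\epsilon(\Gamma)\subset P(\Gamma)$ be the subspace where $|x_v-x_w|>\epsilon$ for all edges $vw$. This is a subpresheaf. If $\Gamma$ has an edge, then $\min_{vw}|x_v-x_w|$ is a positive semialgebraic function on $P(\Gamma)$. By Hardt's theorem (\cite{Hardt}), it is a trivial fibration over some interval $(0,\epsilon_0)$. There are finitely many isomorphism classes in $\cG$. So we may fix a small $\epsilon$ for which $P^\epsilon\to P$ is an equivalence.

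Cover $S^{n-1}$ by finitely many convex open balls of diameter less than $\epsilon/2$. Let $\cO$ be the finite poset of their nonempty intersections, which are all contractible. Consider the poset of tuples $(O_v)\in\cO^V$ with $O_v\cap O_w=\varnothing$ for every edge $vw$. Let $P'(\Gamma)$ be the union of the corresponding products $\prod_vO_v$. Then $P^\epsilon\subset P'\subset P$, so $P$ is a retract of $P'$ in $\cP$.

Every point of $P'(\Gamma)$ lies in a least such product. By the covering theorem, $P'(\Gamma)$ is naturally equivalent to the nerve of this poset. The set of $j$-simplices of the nerve is $\Hom(\Gamma,G_j)$ for the following finite graph $G_j$. Its vertices are the chains $O^0\subset\dots\subset O^j$ in $\cO$, and two chains are adjacent when their largest members are disjoint.

All these nerves have dimension at most $d=k|\cO|$. Hence $P'$ is the colimit of the presheaves $\Hom(-,G_j)$ over $\Delta_{\leq d}^{\op}$. This colimit can be computed over a finite poset (\cite[Lemma 1.2.4.17]{HA}).

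Finally, for any finite graph $G$ without loops, the presheaf $\Hom(-,G)$ on $\cG$ is finite. It is the colimit of the representable presheaves $\Hom(-,G')$ over the finite poset of induced subgraphs $G'\subset G$ with at most $k$ vertices. Indeed, each morphism $\Gamma\to G$ with $\Gamma\in\cG$ factors through a least such $G'$. So $P'$ is finite.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hasse}]
Since $n\geq 4$, each space $P(\Gamma)$ is simply-connected and of finite type. Consider the presheaves $A$ with the following property. For every $f:A\to P$, the component $\Map(A,P)_f$ is nilpotent of finite type, and its map to the corresponding component of $\Map(A,L_pP)$ is a $p$-completion.

The initial presheaf has this property. By the Yoneda lemma, so does every representable presheaf.

A pushout of presheaves gives a homotopy pullback of mapping spaces. Each component of a homotopy pullback of nilpotent spaces of finite type is nilpotent of finite type, and its $p$-completion is the corresponding component of the pullback of the $p$-completions (\cite[Sections 4.4 and 11.2]{MP}). So the property is closed under pushouts. It is also closed under retracts. By Proposition \ref{retract}, it holds for $A=P$.

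Take $f$ to be the identity. Since $\Map(L_pP,L_pP)\simeq\Map(P,L_pP)$, we find that $\Aut_1(P)$ has finitely generated homotopy groups, and that
\[
\pi_i\Aut_1(P)\otimes\ZZ_p\longrightarrow\pi_i\Aut_1(L_pP)
\]
is an isomorphism for all $i\geq 1$. The lemma follows by passing to classifying spaces.
\end{proof}

\end{document}
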